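\documentclass[11pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{hyp}[thm]{Hypothesis}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fd}{\mathfrak d}
\newcommand{\cG}{\mathcal G}
\newcommand{\cU}{\mathcal U}
\newcommand{\cS}{\mathcal S}
\newcommand{\cE}{\mathcal E}
\newcommand{\cO}{\mathcal O}
\newcommand{\Law}{\mathcal L}
\newcommand{\dTV}{d_{\rm TV}}
\newcommand{\dH}{d_{\rm H}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title{Optimal Rates of Gap Universality for $\beta$-Matrix Models\\ in the Multi-Cut Regime}
\author{Claude}
\date{Autonomous unpublished manuscript}
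\maketitle

\begin{abstract}
\noindent For regular multi-cut $\beta$-matrix models and every $\beta>0$, we prove that $m$ consecutive unfolded gaps are within total variation distance $Cm/k$ of their universal law, where $k$ is the distance from their label to the nearest edge label. The bound holds in the whole spectrum, and also conditionally on the distant eigenvalues. For a single gap, with the usual linear normalization, the distance is at most $C/k$. Both rates are attained in the bulk for every potential when $\beta\neq2$. The proof rests on a Lipschitz estimate for an exact transport between log-gases with different boundary conditions.
\end{abstract}

\section{Introduction}

This paper determines how fast the eigenvalue gaps of a $\beta$-matrix model approach their universal law. For general $\beta$, the bulk limit of the Gaussian model was constructed by Valk\'o and Vir\'ag \cite{VV}, and its universality for one-cut potentials goes back to Bourgade, Erd\H os and Yau \cite{BEY1}. Gaps with a fixed label were treated for $\beta\ge1$ in \cite{EY,BEY2}, with an error $N^{-c}$ for a small unspecified $c$. Changes of variables were introduced by Shcherbina \cite{Sh2} and by Bekerman, Figalli and Guionnet \cite{BFG}. With them, Bekerman \cite[Theorem 1.3]{B} proved for every $\beta>0$ that a gap of a multi-cut model converges in law, provided that its label is at distance of order $N$ from the edge labels. The estimates of \cite{BFG,B} compare Lipschitz observables with those of a finite Gaussian model, up to an error $N^{-1/2}(\log N)^2$. They do not quantify the passage to the limit. For Wigner matrices, the rate $N^{-1/2+o(1)}$ is known \cite{Bo,Z}.

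More recently, the limit process has been characterized by its loop equations \cite{BH} and by its DLR equations \cite{As,CL}, and a polynomial decay of its correlations has been proved \cite{DM}. To our knowledge, none of these works gives the order of the error for a gap with a fixed label. Here we find this order, in total variation. We also allow the label to approach the edges and the number of gaps to grow with $N$.

In Section 2 we introduce a log-gas with fixed boundary conditions and estimate the vector field that transports it when these conditions vary. Section 3 turns this estimate into a bound in total variation, and Section 4 returns to the initial model. The main results are Theorems \ref{thm:one}, \ref{thm:block} and \ref{thm:low}.

\medskip
Let $\beta>0$, let $\mathcal A$ be a finite union of closed intervals, and let $V:\mathcal A\to\R$. The eigenvalues $\lambda_1<\dots<\lambda_N$ are distributed on $\mathcal A^N$ according to
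\[
\frac1{Z_V^N}\prod_{i<j}|\lambda_i-\lambda_j|^\beta\exp\Big(-N\sum_iV(\lambda_i)\Big)\prod_id\lambda_i .
\]
The Gaussian model is $V(x)=\beta x^2/4$ on $\R$. The equilibrium measure $\mu_V$ minimizes $\int Vd\mu-\frac\beta2\iint\log|x-y|\,d\mu\, d\mu$. We work throughout under the assumptions of \cite{B}.

\begin{hyp}\label{hyp}\leavevmode
\begin{itemize}
\item $V$ is continuous, and $\liminf_{|x|\to\infty}V(x)/(\beta\log|x|)>1$ if $\mathcal A$ is unbounded.
\item The support $A$ of $\mu_V$ consists of disjoint intervals $A_h=[\alpha_{h,-},\alpha_{h,+}]$, $0\le h\le g$, interior to $\mathcal A$. The density is $\rho_V(x)=S(x)\prod_h\sqrt{|x-\alpha_{h,-}||x-\alpha_{h,+}|}$ with $S>0$ on $A$.
\item $V$ is holomorphic near $A$.
\item $V-\beta\int\log|\cdot-y|\,d\mu_V(y)$ attains its minimum only on $A$.
\end{itemize}
\end{hyp}

\noindent\textbf{Notations}
\begin{itemize}
\item $F_V$ is the distribution function of $\mu_V$, $E_i=F_V^{-1}(i/N)$ and $\epsilon_h=\mu_V(A_h)$. The number of eigenvalues in a fixed small neighbourhood of $A_h$ is $N_h$.
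\item $\mathcal B=\{0,\epsilon_0,\epsilon_0+\epsilon_1,\dots,1\}$, and $k(i)=\dist(i,N\mathcal B)$ is the distance from $i$ to the edge labels.
\item $u_j=NF_V(\lambda_j)$ are the unfolded eigenvalues and $\Delta_j=u_{j+1}-u_j$ their gaps. The gap studied in \cite{B} is $X_i=N\rho_V(E_i)(\lambda_{i+1}-\lambda_i)$.
\item $M_N=\sum_j\delta_{\lambda_j}-N\mu_V$. For a kernel $q$ and a signed measure $M$, $q(M,M)=\iint q\,dM\,dM$.
\item $\Law(X)$ is the law of $X$. The Hellinger distance is $\dH(p,p')=\|\sqrt p-\sqrt{p'}\|_{L^2}$. It dominates $\dTV$, and its square is jointly convex.
\item $a\lesssim b$ means $a\le Cb$, and $a\asymp b$ means $a\lesssim b\lesssim a$. Constants never depend on $N$, $i$ or $m$.
\end{itemize}

Let $\cG_\beta$ be the limit law of $X_i$ in the bulk of the Gaussian model, as in \cite{B}.

\begin{thm}\label{thm:one}
There is $C=C(\beta,V)$ such that for all $N$ and all $1\le i<N$ with $k(i)>0$,
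\[
\dTV\big(\Law(X_i),\cG_\beta\big)\le\frac C{k(i)} .
\]
\end{thm}

The conclusion of \cite[Theorem 1.3]{B} therefore holds as soon as $k(i)\to\infty$, however slowly, and the error is $O(1/N)$ in the bulk. For long blocks of gaps the density varies along the block, and we use the unfolded gaps.

\begin{thm}\label{thm:block}
There are probability measures $\cG^m_\beta$ on $(0,\infty)^m$, depending only on $\beta$ and $m$, with $\cG_\beta^1=\cG_\beta$ and the following property. Let $\kappa>0$ and $\mathcal F_i=\sigma(\lambda_j:|j-i|>\kappa k(i))$. For all $i,m\ge1$ with $i+m\le N$ and $k(i)>0$,
\[
\E\Big[\dH\big(\Law(\Delta_i,\dots,\Delta_{i+m-1}\mid\mathcal F_i),\,\cG^m_\beta\big)^2\Big]\le C\Big(\frac m{k(i)}\Big)^2 ,
\]
where $C=C(\beta,V,\kappa)$. In particular $\dTV\big(\Law(\Delta_i,\dots,\Delta_{i+m-1}),\cG^m_\beta\big)\le Cm/k(i)$.
\end{thm}

Thus any $o(k(i))$ consecutive gaps are jointly universal. Because of the conditioning, they are also asymptotically independent of the gaps in the other cuts and of the edge statistics of \cite[Theorems 1.4 and 1.5]{B}. The next theorem shows that neither the rate nor the length of the block can be improved in general.

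\begin{thm}\label{thm:low}
Assume that $\beta\ne2$, or let $N$ run through a sequence along which $\max_h|\E N_h-N\epsilon_h|$ is bounded away from $0$. There is $c>0$ such that for all large $N$ and all $1\le m\le cN$,
\[
\max_{k(i)\ge cN}\dTV\big(\Law(X_i),\cG_\beta\big)\ge\frac cN,\qquad
\max_{k(i)\ge cN}\dTV\big(\Law(\Delta_i,\dots,\Delta_{i+m-1}),\cG^m_\beta\big)\ge\frac{cm}N .
\]
\end{thm}

For $\beta=2$, the second assumption covers the subsequences on which the discrete Gaussian limit of the filling fractions \cite{BG,Sh1} is not centred. We claim no lower bound for $\beta=2$ with one cut, nor for labels with $k(i)=o(N)$.

\medskip
Following Erd\H os and Yau \cite{EY}, we freeze the particles outside a window and interpolate between boundary conditions by means of the Helffer--Sj\"ostrand equation \cite{HS}. This equation and its comparison principle were also used by Boursier \cite{Bou1,Bou2} for Riesz gases. The small exponent in \cite{EY} comes from a H\"older estimate. Our main step is a Lipschitz estimate without logarithmic loss. It adapts the doubling of variables of Ishii and Lions \cite{IL}, and it uses the fact that the positions $x_a$ are annihilated by the singular part of the equation. They play the role of the harmonic coordinates of homogenization theory. A Caccioppoli inequality then bounds the Fisher information of a block of gaps. The change of variables in Section \ref{sec:ll} and the Gaussian linearization in Section \ref{sec:red} follow ideas of Shcherbina \cite{Sh1,Sh2}. The log-concavity of gaps was exploited earlier in \cite{BKM,J}.

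\section{Fixed Boundary Conditions}

\subsection{Introducing the model}

Let $K$ be a large integer. The labels of the mobile and of the frozen particles are
\[
\Lambda=\{a\in\mathbb Z+\tfrac12:|a|<K\},\qquad\Lambda'=\{j\in\mathbb Z+\tfrac12:K<|j|<2K\}.
\]
The \emph{data} are an increasing family $y_j=(j+h_j)/K$, $j\in\Lambda'$, and a $4$-periodic function $f\in C^6(\R)$. Fix a smooth even function $U$ with $U''\ge\beta$, with bounded derivatives of order at least two, and equal to $\beta\int_{-2}^2\log|x-t|\,dt$ on $[-\frac32,\frac32]$. Put
\[
q_0(s,t)=\delta\sum_{n\in\mathbb Z}(1+|n|)^{-20}\cos\frac{\pi n(s-t)}2,\qquad M=\sum_{a\in\Lambda}(\delta_{x_a}-\delta_{a/K}).
\]
Let $\PP^{y,f}$ be the probability measure proportional to $e^{-H^{y,f}}$ on the increasing configurations $(x_a)_{a\in\Lambda}$ in $(y_{-K-1/2},y_{K+1/2})$, where
\[
H^{y,f}=-\beta\sum_{a<b}\log(x_b-x_a)-\beta\sum_{a,j}\log|x_a-y_j|+\sum_a(KU+f)(x_a)+\tfrac12q_0(M,M).
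\]
The term $q_0$ will absorb the interaction created by unfolding. With $\theta=K^{-1/20}$, the size of the data is
\begin{equation}\label{eq:Q}
Q=1+\|f\|_{C^6}+\max_I\frac{|\sum_{j\in I}h_j|}{|I|\,(|I|/K+\theta)^{-\eps}},
\end{equation}
where $I$ runs over the intervals of consecutive labels in $\Lambda'$. The small constants $\delta>0$ and $\eps\in(0,\frac12]$ depend only on $\beta$ and are fixed below. The data are \emph{admissible} if $Q\le K^{1/10}$. In that case $|h_j|\le Q\theta^{-\eps}\le K^{1/8}$.

For $\tau\in[0,1]$ we write $\PP^\tau$ for the measure with data $(\tau h,\tau f)$. The reference measure $\PP^0$ depends only on $\beta$ and $K$, and it is invariant under $(x_a)\mapsto(-x_{-a})$. We set $\Delta_a=K(x_{a+1}-x_a)$ and $\bar x=(x_{-1/2}+x_{1/2})/2$.

Our theorems follow from the next two propositions. The first is proved in Sections \ref{sec:ll} and \ref{sec:red}, independently of the rest of the paper.

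\begin{prop}\label{prop:red}
There is $\kappa_0=\kappa_0(\beta,V)\in(0,\frac1{24}]$ with the following property. Let $\kappa\le\kappa_0$, let $k=k(i)$ be large and let $\kappa k/4\le K\le\kappa k$. Put $x_a=(u_{i+1/2+a}-i)/K$. On an enlarged probability space there are a $\sigma$-field $\mathcal H\supset\sigma(\lambda_{i+1/2+a}:|a|>K)$, an event $\cO\in\mathcal H$ and $\mathcal H$-measurable data $(y,f)$ such that, on $\cO$, the data are admissible and
\[
\Law\big((x_a)_{a\in\Lambda}\mid\mathcal H\big)=\PP^{y,f}.
\]
Moreover $\PP(\cO^c)\le C_pK^{-p}$ and $\E[Q^p;\cO]\le C_p$ for every $p$.
\end{prop}

\begin{prop}\label{prop:cmp}
Let $(y,f)$ be admissible. Let $I\subset[-K/20,K/20]$ be a set of $m+1$ consecutive labels containing $\pm\frac12$, and let $\Delta_I$ be the vector of its $m$ gaps. Then
\begin{equation}\label{eq:cmp1}
\dH\big(\Law_{\PP^{y,f}}(\Delta_I),\Law_{\PP^0}(\Delta_I)\big)\le CQ\,\frac mK .
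\end{equation}
Moreover, for every bounded measurable $\Theta=\Theta(\Delta_I)$,
\begin{equation}\label{eq:cmp2}
\big|\E^{y,f}[\bar x\Theta]-\E^0[\bar x\Theta]\big|\le\frac{CQ}K\Big(\sup_\tau\E^\tau|\Theta|+mK^{-1/3}\|\Theta\|_\infty\Big).
\end{equation}
\end{prop}

Until the end of Section 3 the data are admissible, $K$ is large, and constants depend only on $\beta$ unless stated otherwise. Along the interpolation, $y_j$ stands for $(j+\tau h_j)/K$, while $h$, $f$ and $Q$ keep their values at $\tau=1$.

\subsection{The transport equation}

We first remove the singularity of the interaction. Fix a smooth $W$ on $\R$ such that $W''$ is even and positive and $W(r)=-\beta\log r$ for $r\ge1$. Put $W_\eta(r)=W(r/\eta)-\beta\log\eta$. Then $W_\eta=-\beta\log$ on $[\eta,\infty)$, and on $\R$
\[
|W_\eta'(r)|+|r|W''_\eta(r)\le C/\eta,\qquad r^2W_\eta''(r)\le C .
\]
In the Hamiltonian of $\PP^\tau$, replace each $-\beta\log|r|$ by $W_\eta(r)$, the difference $r$ being taken in the order of the labels. This defines $H$ and $\PP_\tau\propto e^{-H}$ on all of $\R^\Lambda$. We shall let $\eta\to0$ with $K$ and the data fixed. In Sections 2 and 3, $o(1)$ refers to this limit and is uniform in $\tau$.

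Let $\cS$ be the event that one of the successive differences of $(y_{-K-1/2},x,y_{K+1/2})$ is less than $\eta$. For $r\le\eta$ we have $e^{-W_\eta(r)}\le\eta^\beta e^{-\beta(\eta-r)/\eta}$. Hence $\PP_\tau\to\PP^\tau$ in total variation and with all moments, and
\begin{equation}\label{eq:S}
\E_\tau[(1+|x|);\cS]=O(\eta^{1+\beta}),\qquad\PP_\tau(\text{some successive difference is}\le-r)=O(e^{-\beta r/\eta})
\end{equation}
for fixed $r>0$, with constants depending on $K$ and the data.

Write $x_j=y_j$ for $j\in\Lambda'$, and put
\[
\gamma_{al}=W_\eta''(x_a-x_l),\qquad q_{ab}=\partial_1\partial_2q_0(x_a,x_b),\qquad\cU=KU+\tau f+\int q_0(\cdot,t)\,dM(t).
\]
The smooth part of $\partial_aH$ is $\cU'(x_a)$, and
\[
(\nabla^2H\,v)_a=\sum_{b\ne a}\gamma_{ab}(v_a-v_b)+\Big(\sum_{j\in\Lambda'}\gamma_{aj}+\cU''(x_a)\Big)v_a+\sum_bq_{ab}v_b .
\]
We have $\|\cU-KU\|_{C^3}\le C\delta K$ and $|q_{ab}|\le C\delta$. We take $\delta$ so small that $\cU''(x_a)-\sum_b|q_{ab}|\ge\beta K/2$. In particular $\nabla^2H\ge\beta K/2$.

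Let $L=\sum_a(-\partial_a^2+\partial_aH\,\partial_a)$ and
\[
v=-\frac KQ\int_0^\infty\nabla e^{-tL}(\partial_\tau H)\,dt .
\]
Since $H$ is uniformly convex with bounded derivatives of orders two to six, $v$ and its derivatives up to order two are bounded for fixed $\eta$. The field $Qv/K$ transports $\PP_\tau$ exactly, and $v$ solves the Helffer--Sj\"ostrand equation:
\begin{gather}
\frac d{d\tau}\E_\tau\Theta=\frac QK\,\E_\tau[v\cdot\nabla\Theta],\label{eq:flow}\\
Lv_a+(\nabla^2H\,v)_a=R(x_a),\qquad R(x)=\frac1Q\Big(\sum_{j\in\Lambda'}W_\eta''(x-y_j)h_j-Kf'(x)\Big).\label{eq:HS}
\end{gather}
We use a maximum principle that tolerates exceptional configurations.

\begin{lem}\label{lem:max}
Let $(z_\alpha)$ be finitely many $C^2$ functions with bounded first and second derivatives, and let $Z=\max_\alpha z_\alpha$. Let $\Gamma$ be integrable, and assume that $Lz_\alpha\le\Gamma$ wherever $z_\alpha=Z>0$. Then $\E_\tau[\Gamma;Z>0]\ge0$.
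\end{lem}

\begin{proof}
Take $z>0$ with $\PP_\tau(Z=z)=0$, and put $Z_T=T^{-1}\log(e^{Tz}+\sum_\alpha e^{Tz_\alpha})$. This is a convex function of $(z_\alpha)$, so $0=\E_\tau LZ_T\le\E_\tau\sum_\alpha p_\alpha Lz_\alpha$ with $p_\alpha=e^{T(z_\alpha-Z_T)}$. As $T\to\infty$ these weights vanish on $\{Z<z\}$, and they become uniform on the maximizers on $\{Z>z\}$. Thus $\E_\tau[\Gamma;Z>z]\ge0$. Let $z\downarrow0$.
\end{proof}

\begin{lem}\label{lem:rough}
We have $|v_a|\le C\theta^{-\eps}$ everywhere. Moreover, for a suitable $C$ the event
\[
\cE=\cS^c\cap\big\{\max_a|x_a-a/K|\le CK^{-1/3}\big\}
\]
satisfies $\PP_\tau(\cS^c\setminus\cE)\le e^{-cK}$.
\end{lem}

\begin{proof}
If $v_a=\max_b|v_b|>C\theta^{-\eps}$, then $v_a\ge h_j/Q$ for all $j$, and \eqref{eq:HS} gives $Lv_a\le K-\beta Kv_a/2\le-1$. The same holds for $-v$. Lemma \ref{lem:max}, applied to the functions $\pm v_a-C\theta^{-\eps}$, gives the first claim.

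Let $x^*=(a/K)_a$. At $\tau=0$ the midpoint rule gives $|\partial_aH(x^*)|\le C$. Integration by parts and convexity then yield
\[
\tfrac12\beta K\,\E_0|x-x^*|^2\le\E_0\big[(x-x^*)\cdot(\nabla H(x)-\nabla H(x^*))\big]\le2K+C\sqrt K\,\E_0|x-x^*| .
\]
Hence $\E_0|x-x^*|^2\le C$. By \eqref{eq:flow}, $|\E_\tau x_a-\E_0x_a|\le CK^{-7/8}$. The Poincar\'e inequality now gives $\E_\tau|x-x^*|^2\le C$, and Gaussian concentration gives $|x-x^*|\le C$ with probability at least $1-e^{-cK}$. Off $\cS$ the particles are ordered between the walls. A displacement $r\ge K^{-1/3}$ of one of them then forces $cKr$ of them to be displaced by at least $r/2$. Therefore $Kr^3\le C$.
\end{proof}

\subsection{A Lipschitz estimate for the transport}

Put
\[
\fd(x)=\big(\cos^2(\pi x/2)+\theta^2\big)^{1/2},\qquad\fb=\fd^{-\eps}\ge\tfrac12 .
\]
For $|x|\le\frac52$ we have $\fd(x)\asymp\theta+\dist(x,\{\pm1\})$. Also $|\fb^{(n)}|\le C\eps\fb/\fd^n$ for $n=1,2,3$, and $\sum_{l\in\Lambda\cup\Lambda'}\fb(x_l)\le CK$ on $\cE$. By \eqref{eq:Q} and Abel summation, if $p_j\ge0$ is nonincreasing in $|j|$ on each half of $\Lambda'$, then
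\begin{equation}\label{eq:abel}
\Big|\sum_jp_jh_j\Big|\le CQ\sum_jp_j\fb(y_j).
\end{equation}
All these constants are independent of $\eps$. In particular $|R|+|R'|\le CK$ on $[-\frac12,\frac12]$.

\begin{prop}\label{prop:lip}
There is an event $\cE'\subset\cE$ with $\PP_\tau(\cE')\ge1-e^{-cK}-o(1)$ on which
\[
|v_a|\le C\fb(x_a)\ \text{ for all }a,\qquad|v_a-v_b|\le C|x_a-x_b|\ \text{ whenever }|x_a|,|x_b|\le\tfrac14 .
\]
\end{prop}

\begin{proof}
Let $\varphi(d)=d/(1+d^{1/4})$. It is concave, $0\le\varphi'\le1$, and
\[
\varphi_*(d):=\varphi(d)-d\varphi'(d)\ge d^{5/4}/16\qquad(0\le d\le1).
\]
We modify $\varphi(|d|)$ on $(-\eta,\eta)$ into a nonnegative even $C^2$ function with derivatives $O(1)$ and $O(1/\eta)$. This changes nothing off $\cS$. Let $\omega=\omega_0\fb$, where $\omega_0$ is even, $C^2$, nondecreasing on $\R_+$, equal to $(|x|-\frac14)_+^8$ on $[-2,2]$, and constant outside $[-3,3]$. For large constants $B$ and $\Omega$, set
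\[
\Psi(s,t)=\Omega\big[\varphi(|t-s|)+\omega(s)+\omega(t)\big].
\]
We apply Lemma \ref{lem:max} to the family
\[
z_a^\pm=2\big(\pm v_a-B\fb(x_a)\big),\qquad z_{ab}=v_b-v_a-\Psi(x_a,x_b)\quad(a\ne b).
\]
The event $\cE'=\cE\cap\{Z\le0\}$ has the two required properties, so it remains to bound its probability. Suppose that $Z>0$. Then $|v_l|\le B\fb(x_l)+Z/2$ for all $l\in\Lambda$. Below, $\psi[s,s,r]=\big(\psi(r)-\psi(s)-\psi'(s)(r-s)\big)/(r-s)^2$ is the second divided difference.

\medskip\noindent\emph{Step 1: on $\cE$, a maximizer $z_a^\pm$ satisfies $Lz_a^\pm\le-1$.}
The two signs are treated alike. Let $x=x_a$ and $v_a=B\fb(x)+Z/2$. Equation \eqref{eq:HS} and maximality give
\begin{equation}\label{eq:one}
-\tfrac12Lz_a^+\ge BT+\sum_{j\in\Lambda'}\gamma_{aj}\Big(B\fb(y_j)-\frac{h_j}Q\Big)+\Big[\cU''(x)v_a+\sum_bq_{ab}v_b-K\Big],
\end{equation}
where $T=L(\fb(x_a))+\sum_{l\ne a}\gamma_{al}(\fb(x)-\fb(x_l))$, the sum running over $\Lambda\cup\Lambda'$. On $\cE$ the bracket is at least $cBK$, once $\delta$ is small and $B$ is large.

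Off $\cS$ the singular drift combines with the last sum in $T$, and
\[
T=-\fb''(x)-\beta\sum_{l\ne a}\fb[x,x,x_l]+\cU'(x)\fb'(x).
\]
On $\cE$ we may replace the sum by $K\int_{-2}^2\fb[x,x,t]\,dt$, at the cost $O(K^{2/3}\|\fb\|_{C^3})=O(K^{13/15})$. Since $U'(x)=\beta\,{\rm p.v.}\!\int_{-2}^2dt/(x-t)$, we get
\[
T\ge\beta K\,{\rm p.v.}\!\int_{-2}^2\frac{\fb(x)-\fb(t)}{(x-t)^2}\,dt-C\eps K\frac{\fb(x)}{\fd(x)}-CK^{13/15}.
\]
The integral is at least $-C\eps\fb(x)/\fd(x)$. For $|t-x|\le\fd(x)/4$ this follows from the bound on $\fb''$. For the other $t$, use
\[
\fb(t)-\fb(x)\le2\eps\fb(x)\big(\fd(x)/\fd(t)\big)^{1/2}\mathbf 1_{\fd(t)<\fd(x)}
\]
and the fact that the right side has integral $O(\eps\fb(x)\fd(x))$ over $[-2,2]$.

By \eqref{eq:abel}, for large $B$ the middle term of \eqref{eq:one} is at least $\frac B2\sum_j\gamma_{aj}\fb(y_j)$. Keep only the $y_j$ that lie beyond the nearer of the points $\pm1$, at a distance between $\fd(x)/4$ and $\fd(x)/2$ from it. There are at least $cK\fd(x)$ of them, so this term is at least $cBK\fb(x)/\fd(x)$. We now fix $\eps$ so small that it dominates the terms containing $\eps$. This proves Step 1 and fixes $B$.

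\medskip\noindent\emph{Step 2: on $\cE$, a maximizer $z_{ab}$ satisfies $Lz_{ab}\le-1$.}
Let $s=x_a$, $t=x_b$ and $d=|t-s|$. We have $v_b-v_a=\Psi(s,t)+Z$, and therefore $\Psi(s,t)\le B\fb(s)+B\fb(t)$. Given a small $d_*\le\frac1{20}$, we can choose $\Omega\ge1$ so large that this inequality forces, in every configuration,
\begin{equation}\label{eq:loc}
d\le d_*,\qquad|s|,|t|\le\tfrac14+d_* .
\end{equation}
The constants in the rest of this step do not depend on $d_*$ or $\Omega$. By the symmetries $v\to-v$ and $x\to-x$ of our bounds, we may assume that $s<t$ and $|s|\le t$. Put $p=(t-\frac14)_+$ and $\varrho=p+d$. By \eqref{eq:HS},
\[
-Lz_{ab}=(\nabla^2H\,v)_b-(\nabla^2H\,v)_a-R(t)+R(s)+L(\Psi(x_a,x_b)).
\]
We split the right side into three parts.

(i) \emph{The smooth terms.} On $[-\frac12,\frac12]$ the potential $\mathcal V=\cU-\beta\sum_j\log|\cdot-y_j|$ satisfies $\mathcal V''\ge\beta K/2$ and $\|\mathcal V'\|_{C^2}\le CK$. Hence, for small $d_*$,
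\begin{multline*}
\mathcal V''(t)v_b-\mathcal V''(s)v_a+\sum_l(q_{bl}-q_{al})v_l-R(t)+R(s)+\mathcal V'(s)\partial_s\Psi+\mathcal V'(t)\partial_t\Psi\\
\ge\tfrac12\beta KZ-CKd(1+Z)-C\Omega K\varrho^7\ge-C\Omega K(d+\varrho^7).
\end{multline*}

(ii) \emph{The Laplacian and the interaction of $a$ with $b$.} These give
\[
-\partial_s^2\Psi-\partial_t^2\Psi+\frac{2\beta(v_b-v_a)}{d^2}+\frac{\beta(\partial_s\Psi-\partial_t\Psi)}d\ge\beta\Omega\,\frac{\varphi_*(d)+\omega(t)}{d^2}-C\Omega\varrho^6 .
\]

(iii) \emph{Another mobile particle $l$, at $r=x_l$.} Its contribution is $\beta\Omega T_l$, where
\[
\Omega T_l=\frac{v_b-v_l}{(r-t)^2}+\frac{v_l-v_a}{(r-s)^2}+\frac{\partial_t\Psi}{r-t}+\frac{\partial_s\Psi}{r-s}.
\]
The inequalities $z_{al}\le z_{ab}$ and $z_{lb}\le z_{ab}$ read
\begin{equation}\label{eq:cpl}
v_b-v_l\ge\Psi(s,t)-\Psi(s,r),\qquad v_l-v_a\ge\Psi(s,t)-\Psi(r,t).
\end{equation}
If $r>t$, write the first two terms of $\Omega T_l$ as
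\[
\frac{v_b-v_a}{(r-s)^2}+\Big(\frac1{(r-t)^2}-\frac1{(r-s)^2}\Big)(v_b-v_l).
\]
Use $v_b-v_a\ge\Psi(s,t)$, the first inequality in \eqref{eq:cpl}, and $\varphi(d)-\varphi(r-s)\ge-\varphi'(d)(r-t)$. The terms in $1/(r-t)$ and $1/(r-s)$ coming from $\varphi$ cancel against the drift, and we are left with
\begin{equation}\label{eq:Tl}
T_l\ge\frac{\varphi_*(d)+2\omega(r)}{(r-s)^2}-\omega[s,s,r]-\omega[t,t,r].
\end{equation}
If $r<s$, the same bound holds with $(r-t)^2$ in the first denominator. If $s<r<t$, both inequalities in \eqref{eq:cpl} and the concavity of $\varphi$ give \eqref{eq:Tl} without its first term. We claim that in all cases
\begin{equation}\label{eq:Tl2}
T_l\ge\mathbf 1_{r>t}\,\frac{\varphi_*(d)+\omega(t)}{(r-s)^2}-C\big(\varrho^6+d\,\fb(r)\big).
\end{equation}
If $|r-t|\le2\varrho$, then $|r|\le\frac12$, the divided differences are $O(\varrho^6)$, and $\omega(r)\ge\omega(t)$ when $r>t$. If $|r-t|>2\varrho$, the terms of \eqref{eq:Tl} involving $\omega$ add up to
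\[
\frac{\omega(s)}{(r-s)^2}+\frac{\omega(t)}{(r-t)^2}+\frac{\omega'(s)}{r-s}+\frac{\omega'(t)}{r-t}-\omega(r)\Big|\frac1{(r-t)^2}-\frac1{(r-s)^2}\Big| .
\]
The terms with $\omega'$ are $O(\varrho^6)$. The last one is $O(d\,\fb(r))$, because $\omega_0(r)\le C|r-t|^8$. This proves \eqref{eq:Tl2}.

Adding the three parts, and using $\varrho^6\le C(p^6+d)$, we obtain
\[
-\Omega^{-1}Lz_{ab}\ge c\,\Sigma\,(d^{5/4}+p^8)-CK(p^6+d),\qquad\Sigma=\sum_{l\in\Lambda:\,x_l\ge t}\frac1{(x_l-s)^2}.
\]
We have $\Sigma\ge d^{-2}$, and $\Sigma\ge cK/(d+K^{-1/3})$ on $\cE$. Using the first bound for $d<K^{-2/3}$ and the second otherwise, we get $\Sigma\ge cKd^{-1/2}$. If $p^2\ge C'd^{1/2}$ with $C'$ large, then $c\Sigma p^8$ absorbs $CKp^6$. Otherwise $p^6\le Cd$. Finally $\Sigma d^{5/4}\ge cKd^{3/4}$ absorbs $CKd$ once $d_*$ is small. What remains is at least $c\max(Kd^{3/4},d^{-3/4})\ge c\sqrt K$. This proves Step 2 and fixes $d_*$ and $\Omega$.

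\medskip\noindent\emph{Step 3: exceptional configurations.}
On $\cS^c\setminus\cE$, the computations above and Lemma \ref{lem:rough} give $Lz\le K^C$ for every maximizer $z$. Indeed $\cE$ was used only to sum the weights $\fb(x_l)$, to replace a sum by an integral, and to bound $\Sigma$ from below.

On $\cS$ we allow constants to depend on $K$ and the data. The operator $L$ applied to a barrier gives $O((1+|x|)/\eta)$. The barriers are Lipschitz, so by maximality each singular term between mobile particles is at least $-C\gamma_{ll'}|x_l-x_{l'}|\ge-C/\eta$. For a maximizer $z_{ab}$, the frozen particles contribute $O(1)$ by \eqref{eq:loc}. For a maximizer $z_a^\pm$, the two nearest frozen particles satisfy $|h_j|/Q\le B\fb(y_j)$, so they also contribute at least $-C/\eta$. The other $\gamma_{aj}$ are $O(1)$, except on an event of the second type in \eqref{eq:S}, where they are $O(\eta^{-2})$. By \eqref{eq:S}, the resulting upper bound on $Lz$ has integral $o(1)$ over $\cS$.

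Lemma \ref{lem:max} now gives $\PP_\tau(\cE\cap\{Z>0\})\le K^Ce^{-cK}+o(1)$.
\end{proof}

\section{From Transport to Total Variation}

We first need moment bounds on the scale of single gaps.

\begin{lem}\label{lem:mom}
Let $a<b$ be labels in $[-K/5,K/5]$. Under $\PP^{y,f}$ we have $\E\Delta_a=1+O(Q/K)$, and
\[
\E\big(K(x_b-x_a)\big)^p\le C_p(b-a)^p\qquad\text{for every real }p>-1-\beta(b-a).
\]
\end{lem}

\begin{proof}
By \eqref{eq:flow} and Proposition \ref{prop:lip}, $|\frac d{d\tau}\E_\tau\Delta_a|\le CQK^{-1}\E_\tau\Delta_a+e^{-cK}+o(1)$. Hence
\[
\E^{y,f}\Delta_a=(1+O(Q/K))\,\E^0\Delta_a+O(e^{-cK}).
\]
Apply Proposition \ref{prop:red} to the Gaussian model with $N=\lceil4K/\kappa_0\rceil$, at each $i\in[N/4,3N/4]$. It shows that every gap of that model with index $j\in[N/3,2N/3]$ has mean $(1+O(1/K))\E^0\Delta_a+O(K^{-2})$. By \eqref{eq:mean} below, a smooth average of these means is $1+O(1/N)$. So $\E^0\Delta_a=1+O(1/K)$, and the first claim follows.

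For $a<l<b$, the function $-\log(x_l-x_a)-\log(x_b-x_l)+\log(x_b-x_a)$ is convex. Using also the pair $(a,b)$ itself, we see that $H^{y,f}+\beta n\log(x_b-x_a)$ is convex for every integer $n\le b-a$. Take the least $n\ge1$ with $p>-1-\beta n$. By Pr\'ekopa's theorem, $X=K(x_b-x_a)$ has a density proportional to $t^{\beta n}$ times the density of a positive log-concave variable $Y$. Such a variable satisfies $\E Y^r\asymp(\E Y)^r$ for every $r>-1$, with constants depending only on $r$ \cite{Gu}. Therefore
\[
\E X^p=\E Y^{\beta n+p}/\E Y^{\beta n}\asymp(\E X)^p\asymp(b-a)^p .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:cmp}]
We subtract from $v$ a translation, which does not affect the gaps, and we localize what is left. Let $J$ be the convex hull of $\{x_a:a\in I\}$. Let $\zeta=\zeta_0(\max_{a\in I}|x_a|)$, where $\zeta_0$ is a smooth cutoff equal to $1$ on $[0,\frac1{10}]$ and to $0$ on $[\frac18,\infty)$. Put
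\[
\chi_a=\Big(1-\frac Km\dist(x_a,J)\Big)_+,\qquad\bar v=\frac{\sum_a\chi_a^2v_a}{\sum_a\chi_a^2},\qquad\tilde v_a=v_a-\bar v,\qquad w_a=\zeta\chi_a\tilde v_a .
\]
Then $\sum_a\chi_a^2\tilde v_a=0$, and $\zeta\chi_a>0$ implies $|x_a|\le\frac14$. On $\cE$ we have $\zeta=1$ and $\nabla\zeta=0$.

Let $\nabla^*w=w\cdot\nabla H-\operatorname{div}w$. Since $\chi_a=1$ for $a\in I$, equation \eqref{eq:flow} and an integration by parts give, for any smooth $\Theta$ depending only on $(x_a)_{a\in I}$,
\begin{equation}\label{eq:score}
\frac d{d\tau}\E_\tau[\zeta^2\Theta]=\frac QK\,\E_\tau\Big[\zeta\Theta S+\zeta^2\bar v\sum_{a\in I}\partial_a\Theta\Big],\qquad S=\nabla^*w+(2v-\chi\tilde v)\cdot\nabla\zeta .
\end{equation}
We shall prove that
\begin{equation}\label{eq:fisher}
\limsup_{\eta\to0}\E_\tau S^2\le Cm^2 .
\end{equation}

The second term of $S$ is negligible, since it is bounded by $K$ and vanishes on $\cE$. For the first, we use the standard inequality
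\[
\E_\tau(\nabla^*w)^2\le\mathcal D:=\E_\tau\Big[\sum_a|\nabla w_a|^2+w\cdot\nabla^2H\,w\Big].
\]
Put $\hat\chi=\zeta\chi$ and test \eqref{eq:HS} against $\hat\chi_a^2\tilde v_a$. The term containing $\nabla\bar v$ vanishes because $\sum_a\hat\chi_a^2\tilde v_a=0$. With $\mathbf 1=(1,\dots,1)$, we obtain
\begin{equation}\label{eq:cacc}
\mathcal D=\E_\tau\Big[\sum_a\hat\chi_a^2\tilde v_a\big(R(x_a)-\bar v(\nabla^2H\,\mathbf 1)_a\big)+\sum_a|\nabla\hat\chi_a|^2\tilde v_a^2+\frac12\sum_{a\ne b}(\gamma_{ab}-q_{ab})(\hat\chi_a-\hat\chi_b)^2\tilde v_a\tilde v_b\Big].
\end{equation}
As $r^2W''_\eta(r)\le C$, the integrand is bounded by $K^C$ uniformly in $\eta$. So the complement of $\cE'$ contributes $O(e^{-cK})+o(1)$.

On $\cE'$, put $x_*=x_{1/2}$ and
\[
\ell=|J|+\frac mK,\qquad\hat\ell=\frac{K\ell}m\ge1,\qquad n_*=\sum_{l\in\Lambda}\frac{\ell^2}{\ell^2+(x_l-x_*)^2}\ge\frac m2 .
\]
The particles with $\chi_a>0$ lie within $\ell$ of $x_*$, and at most $5n_*$ particles lie within $2\ell$ of $x_*$. Proposition \ref{prop:lip} gives $|\bar v|\le C$ and
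\[
|\tilde v_l|\le C(\ell+|x_l-x_*|)\,\fb(x_l)\qquad(l\in\Lambda).
\]
In \eqref{eq:cacc}, the first sum and the terms with $q_{ab}$ are therefore $O(n_*\ell K)=O(\hat\ell n_*^2)$. The second sum is $O(\hat\ell^2n_*)$. The terms with $\gamma_{ab}$ in which both particles are within $2\ell$ of $x_*$ add up to $O(\hat\ell^2n_*^2)$. In the remaining terms we use the cancellation $\sum_a\chi_a^2\tilde v_a=0$ once more. They equal
\[
\sum_{|x_b-x_*|>2\ell}\tilde v_b\sum_a\chi_a^2\tilde v_a\Big(\gamma_{ab}-\frac\beta{(x_b-x_*)^2}\Big)=O\Big(n_*\sum_{|x_b-x_*|>2\ell}\frac{\ell^2\,\fb(x_b)}{(x_b-x_*)^2}\Big)=O\big(n_*(n_*+\ell^2K)\big).
\]
Hence the integrand is $O(\hat\ell^2n_*^2)=O(\hat\ell^6n_0^2)$, where
\[
n_0=\sum_{l\in\Lambda}\frac{m^2}{m^2+K^2(x_l-x_*)^2}.
\]
Under $\PP^\tau$, Lemma \ref{lem:mom} gives $\|\hat\ell\|_{12}\le C$ and $\|n_0\|_4\le Cm$. For the latter, the labels $|l|\le Cm$ contribute at most $Cm$. The other labels up to $K/5$ contribute $Cm^2/l^2$ each. Those beyond $K/5$ contribute $Cm^2/K^2$ each, since the particles are ordered. This proves \eqref{eq:fisher}.

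Let $p_\tau$ be the density of the image of $\zeta^2\PP_\tau$ under $\Delta_I$. For a function of the gaps, the last term in \eqref{eq:score} vanishes. The conditional Cauchy--Schwarz inequality then gives $\int(\partial_\tau p_\tau)^2/p_\tau\le(Q/K)^2\E_\tau S^2$, so that
\[
\|\sqrt{p_1}-\sqrt{p_0}\|_{L^2}\le\frac Q{2K}\int_0^1(\E_\tau S^2)^{1/2}d\tau .
\]
Removing $\zeta^2$ costs $O(e^{-cK})+o(1)$. Letting $\eta\to0$ proves \eqref{eq:cmp1}.

For the function $\bar x\Theta(\Delta_I)$, the last term in \eqref{eq:score} is $\zeta^2\bar v\Theta$. Once integrated in $\tau$, the identity extends to bounded measurable $\Theta$. On $\cE'$ we have $|\bar v|\le C$ and $|\bar x|\le CK^{-1/3}$, so \eqref{eq:cmp2} follows from \eqref{eq:fisher}.
\end{proof}

\section{Rates in the initial model}

\subsection{The local law}\label{sec:ll}

We use two known results. The first concerns the Gaussian model with $n$ particles $\xi_a$ and the semicircle law $\sigma$. By \cite[Theorem 1.1, Remark 1.2 and Corollary 1.6]{BMP}, there is $\eta_0>0$ such that for $p\ge1$, $0<\Im z\le\eta_0$, $|\Re z|\le2+\eta_0$ and $0\le x\le n^{2/3}$,
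\begin{equation}\label{eq:BMP}
\Big\|\sum_a\frac1{\xi_a-z}-n\int\frac{d\sigma(\xi)}{\xi-z}\Big\|_p\le\frac{Cp^2}{\Im z},\qquad\PP\big(\max_a|\xi_a|>2+xn^{-2/3}\big)\le Ce^{-cx^{3/4}} .
\end{equation}
The second concerns a small neighbourhood $B=\bigcup_hB_h$ of $A$. All eigenvalues lie in $B$ with probability $1-O(e^{-cN})$. Conditionally on this event,
\begin{equation}\label{eq:Sh}
\sup_N\E\,e^{M_N(\psi)}<\infty\qquad\text{for every real $\psi$ analytic near $\overline B$}.
\end{equation}
This follows from the asymptotics of the Laplace transform in \cite[Theorem 2]{Sh1}, or from the expansion of the partition function in \cite{BG}.

A \emph{bump} of width $w\le1$ is a $C^2$ function $\psi$ supported in an interval of length $w$, with $\|\psi^{(n)}\|_\infty\le w^{-n}$ for $n=0,1,2$. We also count as bumps all functions with $\|\psi\|_{C^2(\R)}\le1$.

\begin{lem}\label{lem:bump}
For every $p$ and every bump $\psi$, $\|M_N(\psi)\|_p\le C_p$. Moreover, for $1\le x\le N^{2/3}$,
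\[
\PP\big(\max_j\dist(\lambda_j,A)>xN^{-2/3}\big)\le C_px^{-p}.
\]
\end{lem}

\begin{proof}
A bump of width $w$ has an almost analytic extension whose $\bar\partial$-derivative is $O(|\Im z|/w^2)$ and is supported in a square of side $O(w)$. By the Cauchy--Green formula and \eqref{eq:BMP}, in the Gaussian model the centred statistic of a bump supported near $[-2,2]$ has $L^p$ norm at most $Cp^2$. It therefore has stretched exponential tails.

We transfer this to $V$. Let $Y=\oint|M_N((z-\cdot)^{-1})|\,|dz|$, the contour consisting of small loops around the $B_h$. By \eqref{eq:Sh} and the uniform boundedness principle, applied to the exponential Orlicz norms of $M_N(\psi)$, we have $\PP(Y>t)\le Ce^{-ct}$ conditionally on all eigenvalues lying in $B$.

Fix $h$, and let $T$ be the increasing map that sends $\sigma$ to $\mu_V|_{A_h}/\epsilon_h$. Both densities vanish like square roots, so $T$ extends to an analytic diffeomorphism near $[-2,2]$. We take $B_h$ to be the image of a small neighbourhood of $[-2,2]$. Put $\ell(\xi,\xi')=\log\frac{T(\xi)-T(\xi')}{\xi-\xi'}$. Condition on the number $n$ of eigenvalues in $B_h$ and on the eigenvalues in $B\setminus B_h$. Let $\xi_a$ be the preimages under $T$ of the former, and let $M'=\sum_a\delta_{\xi_a}-n\sigma$. We use the Euler--Lagrange equations of $\mu_V$ and $\sigma$, continued analytically past the edges. They show that, relative to the Gaussian model restricted to $T^{-1}(B_h)$, the $\xi_a$ have a density proportional to $\exp(\frac\beta2\ell(M',M')+M'(\psi_0))$, where
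\[
\psi_0(\xi)=\beta(n-N\epsilon_h)\Big(\frac{\xi^2}4+\int\ell(\xi,\cdot)\,d\sigma\Big)+\Big(1-\frac\beta2\Big)\log T'(\xi)+\beta\int_{B\setminus B_h}\log|T(\xi)-\lambda|\,dM_N(\lambda).
\]
Let $1\le t\le cN$. On $\{Y\le t\}$, Cauchy's formula bounds the exponent by $Ct^2$, and it bounds $|n-N\epsilon_h|$ and $\|\psi_0\|_{C^2}$ by $Ct$. Jensen's inequality and the Gaussian bounds then show that the normalizing constant is at least $e^{-Ct}$. So for any event $\mathcal C$ concerning $n$ and the $\xi_a$,
\[
\PP(\mathcal C)\le Ce^{-cN}+Ce^{-ct}+e^{Ct^2}\max_{|n-N\epsilon_h|\le Ct}\PP_{\rm Gauss}^n(\mathcal C).
\]
Choosing $t$ to be a small power of the deviation, we see that stretched exponential tails carry over to $\PP$. This proves the second claim. For $\psi$ supported in $B_h$ we have $M_N(\psi)=M'(\psi\circ T)+(n-N\epsilon_h)\sigma(\psi\circ T)$, which proves the first. A general bump is reduced to this case by a partition of unity.
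\end{proof}

Let $k=k(i)$ and $r=\dist(E_i,\partial A)\asymp(k/N)^{2/3}$. Near an edge of $A$, $F_V^{-1}$ is an analytic function of the $2/3$ power of the distance to $\mathcal B$, with nonzero derivative. Consequently, uniformly in $i$ and $N$,
\begin{equation}\label{eq:quant}
z\mapsto r^{-1}\big(F_V^{-1}((i+kz)/N)-E_i\big)
\end{equation}
is holomorphic and bounded near $[-\frac12,\frac12]$, with derivative $\asymp1$ on this interval. Put $r_j=u_j-j+\frac12$.

\begin{lem}\label{lem:lab}
Let $\kappa\le\frac1{24}$, $\kappa k/4\le K\le\kappa k$, $p\ge1$ and $\eps'>0$. There is an event $\cO_0$ with $\PP(\cO_0^c)\le CK^{-p}$ on which $|r_j|\le K^{\eps'}$ for $|j-i|\le6K$, and
\[
\Big\|\mathbf 1_{\cO_0}\max_I\frac{|\sum_{j\in I}r_j|}{|I|\,(|I|/K+\theta)^{-\eps}}\Big\|_p\le C,
\]
where $I$ runs over the intervals of such indices.
\end{lem}

\begin{proof}
We may assume that $p$ is large and $\eps'$ is small. By Lemma \ref{lem:bump}, we may work on the event that all eigenvalues are within $cr$ of $A$.

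Call a \emph{step} of width $w$ a function $\vartheta((NF_V-u)/w)$, where $|u-i|\le k/3$, $1\le w\le k/8$, and $\vartheta$ is a fixed smooth function decreasing from $1$ to $0$ on $[-1,1]$. We claim that $\|M_N(\text{step})\|_p\le C\log(2k/w)$. Steps of widths $w$ and $2w$ differ by a bounded multiple of a bump, so it suffices to treat $w\asymp k$. Suppose that the nearest edge is to the left of $E_i$. The step is then the sum of a multiple of a bump of width $\asymp r$ covering this edge, a function with bounded $C^2$ norm, and a function that vanishes within $cr$ of $A$. If the nearest edge is to the right, the same applies to one minus the step, and $M_N(1)=0$. The claim follows from Lemma \ref{lem:bump}.

Let $\mathcal N(u)=\#\{j:u_j\le u\}$. We bound $\mathcal N$ between steps of width $1$ and take a union bound. This gives $|\mathcal N(u)-u|\le K^{\eps'}-1$ for all $|u-i|\le0.3k$, outside an event of probability $CK^{-p}$. This defines $\cO_0$ and bounds $r_j$. On $\cO_0$, for $I=\{a+1,\dots,b\}$,
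\[
\sum_{j\in I}r_j=-\int_a^b(\mathcal N(u)-u)\,du+O(K^{2\eps'}).
\]
The integral is the centred statistic of a piecewise linear function of $NF_V$. Divided by $|I|$, this function is a step of width $\asymp|I|$ plus a series of bumps with geometrically decreasing coefficients, which accumulate at the two corners. Hence
\[
\Big\|\mathbf 1_{\cO_0}\sum_{j\in I}r_j\Big\|_p\le C|I|\log(2k/|I|)+CK^{2\eps'}.
\]
Every interval is a union of dyadic intervals, at most two of each length, so it suffices to bound the maximum over dyadic intervals. A union bound over those of length $n$ costs a factor $C(K/n)^{1/p}$. The $L^p$ norm in the statement is thus at most
\[
C\sum_{n\text{ dyadic}}(K/n)^{1/p}(n/K+\theta)^\eps\big(\log(2k/n)+K^{2\eps'}/n\big),
\]
which is bounded when $1/p+2\eps'<\eps/20$.
\end{proof}

Since $\Delta_j-1=r_{j+1}-r_j$, summation by parts and Taylor's formula now give, for every $\chi\in C_c^\infty((0,1)\setminus\mathcal B)$ and as $N\to\infty$,
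\begin{equation}\label{eq:mean}
\sum_j\chi(j/N)(\E\Delta_j-1)=-\E M_N(\chi\circ F_V)+o(1)=O(1).
\end{equation}

\subsection{Reduction to fixed boundary conditions}\label{sec:red}

\begin{proof}[Proof of Proposition \ref{prop:red}]
Put $h_a=r_{i+1/2+a}$, so that $x_a=(a+h_a)/K$, and let $y_j=x_j$ for $j\in\Lambda'$. Condition on the eigenvalues whose labels are outside $\Lambda$. We work on the event $\cO_1$ that $|h_j|\le K^{1/8}$ for $K<|j|<6K$. Let
\[
\Phi(x)=F_V^{-1}\Big(\frac{i+Kx}N\Big),\qquad q(s,t)=-\beta\log\frac{\Phi(s)-\Phi(t)}{\Phi'(0)(s-t)} .
\]
By \eqref{eq:quant}, $q$ is $O(\kappa)$ in every $C^n([-6,6]^2)$. We change variables and use the Euler--Lagrange equation $V=\beta\int\log|\cdot-\lambda|\,d\mu_V+\text{const}$ on $A$. Up to a constant, the conditional Hamiltonian of $(x_a)_{a\in\Lambda}$ is then
\[
H^{y,0}-\tfrac12(q_0-q)(M,M)+\sum_af_1(x_a),
\]
where
\begin{multline*}
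f_1(x)=\sum_{a\in\Lambda}q(x,a/K)+\sum_{j\in\Lambda'}q(x,y_j)-K\int_{-2}^2q(x,t)\,dt+\Big(\frac\beta2-1\Big)\log\Phi'(x)\\
-\beta\Big[\sum_{|j|>2K}\log|\Phi(x)-\lambda_{i+1/2+j}|-N\int_{\Phi([-2,2])^c}\log|\Phi(x)-\lambda|\,d\mu_V(\lambda)\Big].
\end{multline*}

We estimate $f_1^{(n)}(x)$ for $1\le n\le7$ and $|x|\le\frac32$. For a function $\psi$ with bounded $C^2$ norm and an interval $I'$ of labels, Taylor's formula and Abel summation give on $\cO_0$
\begin{equation}\label{eq:tay}
\Big|\sum_{j\in I'}\big(\psi(x_j)-\psi(j/K)\big)\Big|\le\frac CK\Big(\max_I\Big|\sum_{j\in I}h_j\Big|+\max_jh_j^2\Big).
\end{equation}
The right side has bounded moments by Lemma \ref{lem:lab}. With the midpoint rule, this controls the first line of $f_1$. Split the bracket by means of a smooth cutoff that equals $1$ on $\Phi([-3,3])$ and vanishes outside $\Phi([-4,4])$. The inner part is again controlled by \eqref{eq:tay}. The $n$-th derivative of the outer part is $M_N(\psi)$, where $|\psi^{(l)}(\lambda)|\le Cr(r+|\lambda-E_i|)^{-1-l}$ for $l\le2$. Such a $\psi$ is a series of bumps with summable coefficients, so Lemma \ref{lem:bump} applies. By the Sobolev inequality, the norm of $f_1-f_1(0)$ in $C^6([-\frac32,\frac32])$ has bounded moments on $\cO_0$.

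We now cut off $f_1-f_1(0)$ and $q$ outside the range of the mobile particles, and extend them to smooth $4$-periodic functions, keeping $q$ symmetric. The Fourier coefficients of $q$ are $O(\kappa(1+|n|)^{-22}(1+|n'|)^{-22})$. So, if $\kappa_0$ is small, the kernel $\Gamma=q_0-q$ satisfies $0\le\Gamma\le2q_0$ as a quadratic form. Let $\mathfrak g$ be an independent centred Gaussian function with covariance $\Gamma$, and put
\[
f_2=\mathfrak g-\int\Gamma(\cdot,t)\,dM(t).
\]
The $C^6$ norm of $\mathfrak g$ has bounded moments, by the decay of the coefficients of $q_0$. So does that of the integral on $\cO_0$, by \eqref{eq:tay}. By the Cameron--Martin formula, given the eigenvalues, $f_2$ has density $\exp(-M(f_2)-\frac12\Gamma(M,M))$ with respect to the law of $\mathfrak g$.

Let $\mathcal H$ be generated by $f_2$ and the eigenvalues outside $\Lambda$. By Bayes' formula, on $\cO_1$ the law of $x$ given $\mathcal H$ is $\PP^{y,f}$ with $f=f_1+f_2$. Put $\cO=\cO_1\cap\{Q\le K^{1/10}\}$. We have shown that $\E[Q^p;\cO_0]\le C_p$, and the bounds in the statement follow.
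\end{proof}

\subsection{The upper bounds}

\begin{proof}[Proof of Theorem \ref{thm:block}]
Let $\nu_K^m$ be the law of $(\Delta_{-1/2},\dots,\Delta_{m-3/2})$ under $\PP^0$. In the setting of Proposition \ref{prop:red}, and for $m\le K/20$, inequality \eqref{eq:cmp1} gives
\begin{equation}\label{eq:main}
\E\,\dH\big(\Law(\Delta_i,\dots,\Delta_{i+m-1}\mid\mathcal H),\nu_K^m\big)^2\le C\frac{m^2}{K^2}\E[Q^2;\cO]+2\PP(\cO^c)\le C\frac{m^2}{K^2}.
\end{equation}
By convexity the same bound holds for any smaller $\sigma$-field, including the trivial one.

For $K\le K'\le2K$, choose a label in a Gaussian model to which \eqref{eq:main} applies with both $K$ and $K'$. This gives $\dH(\nu_K^m,\nu_{K'}^m)\le Cm/K$. Summing over dyadic scales, we find that $\nu^m_K$ converges to a probability measure $\cG_\beta^m$, and that $\dH(\nu_K^m,\cG_\beta^m)\le Cm/K$.

We may assume that $\kappa\le\kappa_0$. Take $K=\lfloor\kappa k(i)\rfloor$, so that $\mathcal F_i\subset\mathcal H$, and apply \eqref{eq:main}. If $k(i)$ is bounded or $m>K/20$, the claim is trivial. The identity $\cG^1_\beta=\cG_\beta$ follows from the next proof, applied to the Gaussian model.
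\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:one}]
Take $K=\lfloor\kappa_0k(i)\rfloor$ large, and write $\Delta=\Delta_i$ and $t=\log\Delta$. By Theorem \ref{thm:block}, it suffices to show that $\dTV(\Law(X_i),\Law(\Delta))\le C/K$. We have $X_i=K(\Phi(x_{1/2})-\Phi(x_{-1/2}))/\Phi'(0)$, and so
\begin{equation}\label{eq:X}
\log X_i=t+e_0+e_1,\qquad e_0=\log\frac{\Phi'(\bar x)}{\Phi'(0)}=c_i\bar x+O(\bar x^2),
\end{equation}
where $|c_i|\le C$ and, at fixed $\bar x$, $|e_1|+|\partial_te_1|\le C\Delta^2/K^2$. The fluctuations of $\bar x$ are larger than $1/K$, so we must exploit a cancellation.

On $\cO$, condition on $\mathcal H$, on $\bar x$ and on all $x_l$ with $l\ne\pm\frac12$. Then $t$ has a density $\pi(t)\propto\exp((1+\beta)t-\hat H(e^t))$, where $\hat H$ is even and convex and tends to infinity when the pair meets a neighbour. Hence $\pi'=(1+\beta-Y)\pi$, where $Y=\Delta\hat H'(\Delta)$ is nonnegative and nondecreasing in $t$. It follows that $\int Y\pi=1+\beta$ and $\|\pi'\|_{L^1}\le2(1+\beta)$. Explicitly,
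\[
Y=\sum_{l\in\Lambda\cup\Lambda',\ l\ne\pm1/2}\frac{\beta\Delta^2/2}{K^2(x_l-\bar x)^2-\Delta^2/4}+O(\Delta^2/K).
\]
If $d_l/K$ is the distance from $x_l$ to the pair, the $l$-th term is at most $C\min(\Delta/d_l,\Delta^2/d_l^2)$. By Lemma \ref{lem:mom} and H\"older's inequality, its $L^{1+\beta/2}$ norm is at most $C/l^2$ under any admissible measure. Let $Y_0$ be the minimum of $K^{1/20}$ and the sum over $|l|\le K^{1/4}$. Then $Y_0$ is nondecreasing in $t$, $\E Y_0\le C$, and $\E|Y-Y_0|\le CK^{-c}$.

On $\{\Delta\le K^{1/4}\}$, the map $t\mapsto t+e_1$ is $O(K^{-3/2})$-close to the identity in $C^1$. Since $\|\pi'\|_{L^1}\le C$ and $\PP(\Delta>K^{1/4})\le CK^{-2}$, dropping $e_1$ costs $O(K^{-3/2})$ in total variation. Next, the function $(1+\beta-Y_0)\pi$ has total variation $O(K^{1/20})$, and it differs from $\pi'$ by $(Y-Y_0)\pi$. So for every measurable $\psi$ with $|\psi|\le1$,
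\[
\int\big(\psi(t+e_0)-\psi(t)\big)\pi\,dt=e_0\int\psi\,(Y_0-1-\beta)\pi\,dt+O\Big(K^{1/20}e_0^2+|e_0|\int|Y-Y_0|\pi\,dt\Big).
\]
By Lemma \ref{lem:lab}, $|\bar x|\le K^{\eps'-1}$ outside an event of probability $O(K^{-10})$. Taking $\eps'$ small, we obtain
\[
\E\psi(\log X_i)-\E\psi(\log\Delta)=c_i\E[\bar x\Theta;\cO]+O(K^{-1-c}),\qquad\Theta=\psi(\log\Delta)(Y_0-1-\beta).
\]
The function $\Theta$ depends on $m=O(K^{1/4})$ gaps. It satisfies $\|\Theta\|_\infty\le CK^{1/20}$ and $\E^\tau|\Theta|\le C$. It is also invariant under the reflection $(x_a)\mapsto(-x_{-a})$, so $\E^0[\bar x\Theta]=0$. By \eqref{eq:cmp2}, $|\E^{y,f}[\bar x\Theta]|\le CQ/K$, and averaging over the data completes the proof.
\end{proof}

\subsection{The lower bound}

\begin{proof}[Proof of Theorem \ref{thm:low}]
Suppose that the theorem fails. Then, along a subsequence, one of the following holds uniformly over $k(i)\ge cN$, for every fixed $c>0$:
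\begin{itemize}
\item[(a)] for some $m=m_N=o(N)$, the distance for the block of $m$ gaps is $o(m/N)$;
\item[(b)] $\dTV(\Law(X_i),\cG_\beta)=o(1/N)$.
\end{itemize}
By Lemma \ref{lem:bump}, along a further subsequence $\E M_N$ converges to a distribution $\nu$ supported in $A$, with $\nu(1)=0$. We first show that
\begin{equation}\label{eq:nu}
\nu=b_h\rho_V'\quad\text{in the interior of }A_h,\text{ for some constants }b_h .
\end{equation}
We may restrict all expectations to the event that $|r_j|\le N^{\eps'}$ for the bulk labels involved.

\emph{Case (a).} Let $w_l=\min(l+1,m-l)/m$ and $D_i=\sum_{l=0}^{m-1}w_l(\Delta_{i+l}-1)$. This is an affine function of $m+1$ positions, whose coefficients are $O(K/m)$ and add up to zero. Let $J$ be the convex hull of these positions and $\bar w$ the average of a vector $w$ over their labels. Their mutual interactions give
\[
w\cdot\nabla^2H^{y,f}w\ge\beta m|J|^{-2}\sum(w_a-\bar w)^2 .
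\]
The Brascamp--Lieb inequality \cite{BL} and Lemma \ref{lem:mom} then show that, under $\PP^{y,f}$, $D_i$ has variance $O(1)$ and mean $O(Qm/K)$. By log-concavity $\|D_i\|_4\le CQ$. Thus $D_i$ has a bounded fourth moment in the initial model. It also has a bounded fourth moment under $\cG_\beta^m$, where it is centred. Splitting at $|D_i|=T$ and using the Hellinger bound of Theorem \ref{thm:block} on the tail, we get
\[
|\E D_i|\le2T\,\dTV+\frac CT\,\dH\le T\,o\Big(\frac mN\Big)+\frac{Cm}{TN}.
\]
Hence $\E D_i=o(m/N)$. Sum this against $\chi(i/N)$ and divide by $\sum_lw_l\asymp m$. Since $m=o(N)$ and $\E\Delta_j=1+O(1/N)$, the left side of \eqref{eq:mean} tends to zero. This gives \eqref{eq:nu} with $b_h=0$.

\emph{Case (b).} Let $\psi_T$ be smooth, zero on $[0,T]$ and equal to the identity on $[2T,\infty)$, with bounded derivatives. By \eqref{eq:X},
\[
\E\psi_T(X_i)-\E\psi_T(\Delta_i)=c_i\E[\bar x\,\Delta_i\psi_T'(\Delta_i)]+o(1/N).
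\]
Apply \eqref{eq:cmp2} with $m=1$ to $\Delta_i\psi_T'(\Delta_i)$, truncated at $K^{1/4}$. It shows that the right side is $O(1/(TN))+o(1/N)$. The Hellinger bound gives $\E\psi_T(\Delta_i)-\cG_\beta(\psi_T)=O(1/(TN))$. The function $x-\psi_T(x)$ is bounded, so (b) applies to it. Since $\cG_\beta$ has mean $1$, we conclude that $\E X_i=1+o(1/N)$. Summation by parts, as in \eqref{eq:mean}, gives
\[
\sum_j\chi(j/N)(\E X_j-1)=-\E M_N(G)+o(1),\qquad G'=\big((\chi\circ F_V)\rho_V\big)'/\rho_V .
\]
So $\nu(G)=0$ for every $\chi$. This means that the compactly supported primitive of $\nu$ is proportional to $\rho_V$ inside each cut, which is \eqref{eq:nu}.

\emph{Conclusion.} Let $\psi$ be smooth and compactly supported in the interior of $A$. The first loop equation, obtained by integration by parts, reads
\[
\E\Big[M_N(\Xi\psi)+\Big(1-\frac\beta2\Big)\frac1N\sum_j\psi'(\lambda_j)+\frac\beta{2N}\iint\frac{\psi(x)-\psi(y)}{x-y}\,dM_N\,dM_N\Big]=0,
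\]
where $\Xi\psi(x)=-\beta\,{\rm p.v.}\!\int\psi(y)(x-y)^{-1}d\mu_V(y)$. The double integral has bounded expectation, by Fourier expansion of $\psi$ and Lemma \ref{lem:bump}. In the limit we obtain, in the interior of $A$,
\[
\beta\;{\rm p.v.}\!\int\frac{\nu(dx)}{y-x}=\Big(1-\frac\beta2\Big)\frac{\rho_V'(y)}{\rho_V(y)} .
\]
By \eqref{eq:nu}, $\nu=\sum_hb_h\rho_V'\mathbf 1_{A_h}+\nu_0$, where $\nu_0$ is supported at the edges. The Hilbert transform of $\rho_V\mathbf 1_{A_h}$ is analytic on each closed cut, by the Euler--Lagrange equation. Hence the terms $\rho'_V\mathbf 1_{A_h}$ contribute a bounded function to the left side. Near an edge $\alpha$ we have $\rho_V'/\rho_V=\frac1{2(y-\alpha)}+O(1)$. Comparing the poles gives
\[
\nu_0=\frac{2-\beta}{4\beta}\sum_{\alpha\in\partial A}\delta_\alpha .
\]
Since $\int_{A_h}\rho_V'=0$ and $\nu(1)=0$, we must have $\beta=2$. Then $\nu$ gives mass zero to every cut, that is, $\E N_h-N\epsilon_h\to0$ for all $h$. This contradicts the assumption of the theorem.
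\end{proof}

\begin{thebibliography}{99}\small

\bibitem{As} T.~Assiotis. Uniqueness for DLR equations of $\mathsf{Sine}_\beta$. arXiv:2609.06832.

\bibitem{BKM} J.~Baslingker, M.~Krishnapur and M.~Madiman. Log-concavity in one-dimensional Coulomb gases and related ensembles. Preprint, 2024.

\bibitem{B} F.~Bekerman. Transport maps for $\beta$-matrix models in the multi-cut regime. arXiv:1512.00302.

\bibitem{BFG} F.~Bekerman, A.~Figalli and A.~Guionnet. Transport maps for $\beta$-matrix models and universality. \emph{Comm. Math. Phys.} 338, 2015.

\bibitem{BG} G.~Borot and A.~Guionnet. Asymptotic expansion of beta matrix models in the multi-cut regime. arXiv:1303.1045.

\bibitem{Bo} P.~Bourgade. Extreme gaps between eigenvalues of Wigner matrices. \emph{J. Eur. Math. Soc.} 24, 2022.

\bibitem{BEY1} P.~Bourgade, L.~Erd\H os and H.-T.~Yau. Universality of general $\beta$-ensembles. \emph{Duke Math. J.} 163, 2014.

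\bibitem{BEY2} P.~Bourgade, L.~Erd\H os and H.-T.~Yau. Edge universality of beta ensembles. \emph{Comm. Math. Phys.} 332, 2014.

\bibitem{BH} P.~Bourgade and J.~Huang. Loop equations characterize random matrix statistics. arXiv:2607.07617.

\bibitem{BMP} P.~Bourgade, K.~Mody and M.~Pain. Optimal local law and central limit theorem for $\beta$-ensembles. \emph{Comm. Math. Phys.} 390, 2022. arXiv:2103.06841.

\bibitem{Bou1} J.~Boursier. Optimal local laws and CLT for the circular Riesz gas. arXiv:2112.05881.

\bibitem{Bou2} J.~Boursier. Decay of correlations and thermodynamic limit for the circular Riesz gas. arXiv:2209.00396.

\bibitem{BL} H.~J.~Brascamp and E.~H.~Lieb. On extensions of the Brunn--Minkowski and Pr\'ekopa--Leindler theorems. \emph{J. Funct. Anal.} 22, 1976.

\bibitem{CL} S.~Chabredier and T.~Lebl\'e. DLR variational principle for the one-dimensional log-gas and another proof of existence of Sine-beta. arXiv:2611.19271.

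\bibitem{DM} L.~Dumaz and M.~Malvy. Long-range correlation of the Sine$_\beta$ point process. arXiv:2603.15289.

\bibitem{EY} L.~Erd\H os and H.-T.~Yau. Gap universality of generalized Wigner and $\beta$-ensembles. \emph{J. Eur. Math. Soc.} 17, 2015.

\bibitem{Gu} O.~Gu\'edon. Kahane--Khinchine type inequalities for negative exponent. \emph{Mathematika} 46, 1999.

\bibitem{HS} B.~Helffer and J.~Sj\"ostrand. On the correlation for Kac-like models in the convex case. \emph{J. Stat. Phys.} 74, 1994.

\bibitem{IL} H.~Ishii and P.-L.~Lions. Viscosity solutions of fully nonlinear second-order elliptic partial differential equations. \emph{J. Differential Equations} 83, 1990.

\bibitem{J} S.~G.~G.~Johnston. Log-concavity and concentration bounds for $\beta$-ensemble gaps. arXiv:2601.04869.

\bibitem{Sh1} M.~Shcherbina. Fluctuations of linear eigenvalue statistics of $\beta$ matrix models in the multi-cut regime. \emph{J. Stat. Phys.} 151, 2013. arXiv:1205.7062.

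\bibitem{Sh2} M.~Shcherbina. Change of variables as a method to study general $\beta$-models: bulk universality. \emph{J. Math. Phys.} 55, 2014.

\bibitem{VV} B.~Valk\'o and B.~Vir\'ag. Continuum limits of random matrices and the Brownian carousel. \emph{Invent. Math.} 177, 2009.

\bibitem{Z} A.~Zhang. Quantitative gap universality for Wigner matrices. arXiv:2507.20442.

\end{thebibliography}

\end{document}
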